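\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tC}{\mathtt C}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title{Third derivatives of optimal transport potentials on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider optimal transport with quadratic cost between arbitrary bounded convex domains in $\R^n$. For positive Lipschitz densities we prove that the potential lies in $W^{3,p}$ up to the boundary for every $p<2$, and that this fails for $p=2$. For H\"older densities we prove that the optimal map is differentiable, with invertible derivative, outside a set of Hausdorff dimension at most $n-2$. This bound is also sharp. At an individual boundary point, regularity is not decided by the local geometry: we find two polytopes in $\R^3$ that coincide near a common vertex, for which the optimal map fixes the vertex and is not Lipschitz there. This answers a question of Collins and Tong negatively. We also give a counterexample to a Liouville theorem conjectured by Collins, Tong and Yau.
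\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega,\Omega'\subset\R^n$, $n\ge2$, be bounded convex domains carrying positive densities $g,g'$ of equal mass. By Brenier's theorem \cite{Br}, the optimal map for the quadratic cost is the gradient of a convex function $u$, which solves
\begin{equation}\label{OT}
\det D^2u=\frac{g(x)}{g'(\nabla u(x))}\quad\text{in }\Omega,\qquad \nabla u(\Omega)=\Omega'.
\end{equation}
This paper asks how smooth $u$ is at the boundary when the domains are only assumed to be convex. The known results are of two kinds.
\begin{itemize}
\item If the boundaries are regular enough and the densities are H\"older, then $D^2u$ is H\"older continuous on $\overline\Omega$. This goes back to Delano\"e \cite{De}, Caffarelli \cite{C4} and Urbas \cite{Ur} for uniformly convex domains. Chen-Liu-Wang \cite{CLW} proved it for convex $C^{1,1}$ domains, and Collins-Tong \cite{CT} for convex $C^{1,\beta}$ domains.
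\item For general convex domains, Caffarelli \cite{C2,C3} proved that $u\in C^{1,\delta}(\overline\Omega)$. Savin-Yu \cite{SY} obtained $C^{1,1-\eps}$ and $W^{2,p}$ estimates in the plane for constant densities. Collins-Tong \cite{CT} found a monotonicity formula and used it to prove these estimates in all dimensions for Dini densities. Chen-Li-Wang \cite{ChLW} extended them to continuous densities.
\end{itemize}
Since $D^2u$ can be unbounded, the second group of results cannot be improved in the H\"older scale. To our knowledge, no global estimate of order higher than two was known for general convex domains. We show that a full additional derivative is available in the Sobolev scale.

\begin{theorem}\label{A}
Let $\Omega,\Omega'$ be bounded convex domains, and let $g,g'$ be positive and Lipschitz on their closures. Then $u\in W^{3,p}(\Omega)$ for every $p<2$. More generally,
\[
\int_\Omega \dist(x,\partial\Omega)^{\theta}\,|D^3u|^p\,dx\le C\qquad\text{whenever } 1<p<\infty,\quad \theta>p-2 .
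\]
The constant depends only on $n,p,\theta$, the Lipschitz norms and lower bounds of $g,g'$, and the inner and outer radii of the domains.
\end{theorem}

The second result bounds the size of the set where second derivatives misbehave.

\begin{theorem}\label{B}
Let $\Omega,\Omega'$ be bounded convex domains, and let $g,g'$ be positive and $C^{0,\alpha}$ on their closures, $0<\alpha\le 1$. For each $0<\gamma<\alpha$ there is a set $\Sigma_\gamma\subset\partial\Omega$ with $\dim_{\mathcal H}\Sigma_\gamma\le n-2+\gamma$ such that, at every $x_0\in\partial\Omega\setminus\Sigma_\gamma$,
\[
u(x)=u(x_0)+\nabla u(x_0)\cdot(x-x_0)+\tfrac12(x-x_0)\cdot A(x-x_0)+O(|x-x_0|^{2+\gamma})
\]
for a positive definite matrix $A$. Moreover:
\begin{enumerate}
\item $\nabla u:\overline\Omega\to\overline{\Omega'}$ is differentiable, with invertible derivative, outside a set of Hausdorff dimension at most $n-2$;
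\item the homeomorphism $\nabla u:\partial\Omega\to\partial\Omega'$ and its inverse preserve $\mathcal H^{n-1}$-null sets.
\end{enumerate}
\end{theorem}

Both thresholds are optimal. In every dimension there is an example with constant densities in which $u\notin W^{3,2}(\Omega)$ and the exceptional set in (1) has dimension $n-2$; see Proposition~\ref{sharp}.

One would next like to recognize the singular points from the shape of the domains. Collins and Tong call the sections of $u$ \emph{round} at a point when, for nondegenerate densities, $u$ is pointwise $C^{1,1}$ there. Roundness forces the two tangent cones to admit a homogeneous optimal transport map, and they ask whether the converse holds \cite[Question 1]{CT}. They prove that it does for polygons and for strongly oblique cones. Collins-Firester-Tong \cite{CFT} prove roundness for further classes of cones, show that homogeneous maps need not be unique, and propose a stability criterion for pairs of cones that should govern pointwise $C^{1,1}$ regularity. We show that no criterion depending only on the germs of the domains can exist, already for polytopes in $\R^3$. Set
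\begin{equation}\label{cone}
\tC=\{x\in\R^3:\ x_1,x_2,x_3>0,\ \ x_3<x_1+x_2\}.
\end{equation}

\begin{theorem}\label{C}
Let $g=g'=1$ and
\[
\Omega_\lambda=\tC\cap\big((0,\lambda)\times(0,\lambda^{-1})\times(0,1)\big),\qquad
\Omega'_\lambda=\tC\cap\big((0,\lambda^{-1})\times(0,\lambda)\times(0,1)\big).
\]
The optimal map from $\Omega_\lambda$ to $\Omega'_\lambda$ fixes the origin. For $\lambda=1$ it is the identity. For all large $\lambda$ the sections at the origin are not round, and $\limsup_{x\to0}|x|^{-2}(u(x)-u(0))=\infty$.
\end{theorem}

Both tangent cones here equal $\tC$, so the identity is a homogeneous optimal map between them. Taking products with a cube gives examples in all dimensions $n\ge3$.

Our last result concerns degenerate densities. In their study of complete Calabi-Yau metrics, Collins-Tong-Yau \cite[Conjecture 1]{CTY} proposed a Liouville theorem for a family of transport problems on cones. On the quadrant it predicts that the non-negative solutions of
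\begin{equation}\label{deg}
(\varphi_{x_1}+\varphi_{x_2})^k\det D^2\varphi=1\ \text{ in }\R_+^2,\qquad \varphi_{x_1}+\varphi_{x_2}=0\ \text{ on }\partial\R_+^2
\end{equation}
are, up to trivial modifications, homogeneous of degree $1+\frac2{k+2}$.

\begin{theorem}\label{D}
For every integer $k\ge1$, problem \eqref{deg} has a one-parameter family of non-negative convex solutions that grow quadratically along $\partial\R^2_+$ and are $O(|x|^{1+\frac1{k+1}})$ along the diagonal.
\end{theorem}

The main tool for Theorems~\ref{A} and~\ref{B} is Theorem~\ref{main}. It bounds the distance from $u$ to a quadratic polynomial, at every boundary point and every scale, by the non-flatness of the two boundaries. The bound is linear in the non-flatness, requires no smallness, and discounts larger scales at almost the optimal rate. The non-flatness of a convex boundary at scale $s$ has average size $O(s)$, because its curvature is a finite measure. This is where the exponent $2$ and the codimension $2$ come from.

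The comparison with a reflected Dirichlet solution in that proof is taken from Caffarelli \cite{C4} and Chen-Liu-Wang \cite[Section 6]{CLW}; see also \cite[Theorem 5.3]{CT}. The iteration follows the pattern of \cite{C1,JW}. Weighted $L^2$ bounds for $D^3u$ were obtained by Kolesnikov \cite{Ko}, by a different method, for smooth densities on $\R^n$.

Our results build on \cite{CT} and do not replace it. Theorems~\ref{A} and~\ref{B} start from its $C^{1,1-\eps}$ estimate, and Theorem~\ref{C} uses its monotonicity formula. We do not describe $u$ at the exceptional points, and in particular we do not prove uniqueness of blow-ups there.

Section~\ref{s2} collects preliminary estimates. Section~\ref{s3} proves the approximation theorem, and Section~\ref{s4} deduces Theorems~\ref{A} and~\ref{B}. Theorems~\ref{C} and~\ref{D} are proved in Sections~\ref{s5} and~\ref{s6}.

\section{Preliminaries}\label{s2}

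In Sections~\ref{s2}--\ref{s4} the densities are positive and $C^{0,\alpha}$ up to the boundary. Constants $c,C$ may depend on $n$, $\alpha$, the norms and lower bounds of the densities, the inner and outer radii of the domains, and any exponents that have been fixed. They do not depend on the base point or the scale. We will often use that, for $x\in\overline\Omega$ and $r\le1$, the set $\Omega\cap B_r(x)$ contains a ball of radius $cr$.

Let $v$ be the dual potential and put $f=g/g'(\nabla u)$. By \cite{C1,C2,C3}, $u$ is $C^2$ in $\Omega$, and $\nabla u:\overline\Omega\to\overline{\Omega'}$ is a homeomorphism with inverse $\nabla v$ that takes boundary to boundary. We rely on the following estimate.

\begin{theorem}[{\cite[Theorem 5.1]{CT}}]\label{CT}
For every $\eps>0$ we have $\|\nabla u\|_{C^{1-\eps}(\overline\Omega)}+\|\nabla v\|_{C^{1-\eps}(\overline{\Omega'})}\le C$.
\end{theorem}

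\subsection{Size of sections}

\begin{lem}\label{two}
For every $\eps\in(0,1)$ and all $x,x_0\in\overline\Omega$,
\begin{gather}
c|x-x_0|^{1+\eps}\le|\nabla u(x)-\nabla u(x_0)|\le C|x-x_0|^{1-\eps},\label{grad}\\
c|x-x_0|^{2+\eps}\le u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0)\le C|x-x_0|^{2-\eps}.\label{sec}
\end{gather}
\end{lem}

\begin{proof}
Only the lower bound in \eqref{sec} is not immediate from Theorem~\ref{CT}. Let $S\subset\overline\Omega$ be the convex set where the middle term of \eqref{sec} is at most $h$, with $0<h\le C$. Let $E$ be the John ellipsoid of $S$. The gradient image of the concentric ellipsoid of half the size has volume at most $Ch^n/|E|$. Since $f\ge c$, this gives $|S|\le Ch^{n/2}$.

By the upper bound in \eqref{sec} with exponent $\eps'$, the set $S$ contains a ball of radius $ch^{1/(2-\eps')}$. Convexity then gives
\[
\operatorname{diam}S\le Ch^{\frac n2-\frac{n-1}{2-\eps'}}.
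\]
Choosing $\eps'$ small proves the claim.
\end{proof}

\subsection{An interior estimate}
We need the interior theory in a form that is linear in the distance to a quadratic polynomial.

\begin{lem}\label{int}
Let $S$ be a convex domain of diameter at most $r$ that contains a ball of radius $r/E$. Let $U\in C(\overline S)$ be convex, equal to a constant $h$ on $\partial S$, and an Alexandrov solution of $\det D^2U=F$. Assume $\Lambda^{-1}\le F\le\Lambda$ and $r^{1/2}[F]_{C^{1/2}(S)}\le\Lambda$, and put
\[
S_\theta=\{h-U\ge\theta(h-\min U)\}.
\]
Then $|D^2U|\le CE^2$ on $S_{1/8}$. If $F$ is Lipschitz on $S_{1/8}$, then for $1<q<\infty$ and every polynomial $P$ of degree at most two,
\[
r^{-n/q}\|D^3U\|_{L^q(S_{1/4})}\le CE^3\Big(r^{-3}\|U-P\|_{L^\infty(S)}+\|\nabla F\|_{L^\infty(S_{1/8})}\Big).
\]
Here $C=C(n,q,\Lambda)$.
\end{lem}

\begin{proof}
Choose an affine map $T$ with $B_1\subset T(S)\subset B_n$. Then $\|DT\|\le nE/r$ and $\|DT^{-1}\|\le r$. Replacing $U$ by $|\det DT|^{2/n}U\circ T^{-1}$, we see that it suffices to treat the case $B_1\subset S\subset B_n$, with $r$ and $E$ omitted from the estimates.

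In that case Caffarelli's interior estimates (\cite{C1}; see \cite[Chapter 4]{Fi}) bound $U$ in $C^{2,1/2}(S_{1/8})$ and give $D^2U\ge cI$ there. Also, $S_{1/4}$ is at distance at least $c$ from the complement of $S_{1/8}$. Taking difference quotients shows that $U\in W^{3,q}_{\rm loc}$ in the interior of $S_{1/8}$.

Since $\partial_jP$ is affine, the function $z=\partial_j(U-P)$ solves $U^{kl}z_{kl}=F_j/F$. For concentric balls $B_t\subset B_{t'}\subset S_{1/8}$ with $t\ge c$, the $W^{2,q}$ estimate \cite[Theorem 9.11]{GT} gives
\[
\|D^3U\|_{L^q(B_t)}\le C\|\nabla F\|_\infty+C(t'-t)^{-2}\|\nabla(U-P)\|_{L^q(B_{t'})}.
\]
By interpolation, the last term is at most $\frac12\|D^3U\|_{L^q(B_{t'})}+C(t'-t)^{-3}\|U-P\|_\infty$. The usual iteration in $t$ absorbs the first of these terms. Covering $S_{1/4}$ by such balls finishes the proof.
\end{proof}

\subsection{Flatness of convex boundaries}

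\begin{defn}
For $z\in\partial\Omega$ and $s>0$, let $\beta_\Omega(z,s)$ be the least $\beta\in[0,1]$ such that
\[
B_s(z)\cap\{(x-z)\cdot\nu>\beta s\}\subset\Omega
\]
for every inner unit normal $\nu$ of a supporting hyperplane at $z$.
\end{defn}

Note that $s\beta_\Omega(z,s)$ is non-decreasing in $s$.

\begin{lem}\label{count}
Let $0<t\le s\le1$. If the points $z_i\in\partial\Omega$ are $t$-separated, then $\sum_i\beta_\Omega(z_i,s)\le Cs\,t^{1-n}$.
\end{lem}

\begin{proof}
There are at most $Ct^{1-n}$ points, so we may assume that $s$ is small. It suffices to work in one of finitely many charts in which $\Omega$ is the epigraph of a Lipschitz convex function $\phi$ on a ball in $\R^{n-1}$. In such a chart $\Delta\phi$ is a measure of mass at most $C$.

Let $z'$ be the projection of $z\in\partial\Omega$, and let $\ell$ be a supporting affine function of $\phi$ at $z'$. Let $m(\tau)$ be the mean of $\phi-\ell$ over $\partial B_\tau(z')$. Then $m$ is convex and $m(0)=0$, and the left derivative of $m$ is $c_n\tau^{2-n}\Delta\phi(B_\tau(z'))$. As $\phi-\ell$ is non-negative and subharmonic,
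\[
\sup_{B_s(z')}(\phi-\ell)\le Cm(2s)\le Cs^{3-n}\Delta\phi(B_{2s}(z')).
\]
Hence $\beta_\Omega(z,s)\le Cs^{2-n}\Delta\phi(B_{2s}(z'))$. Each point lies in at most $C(s/t)^{n-1}$ of the balls $B_{2s}(z_i')$, and the lemma follows by summation.
\end{proof}

\section{Approximation by quadratic polynomials}\label{s3}

For $x_0\in\partial\Omega$ and $r,s\in(0,1]$ define
\[
b(x_0,s)=\beta_\Omega(x_0,s)+\beta_{\Omega'}(\nabla u(x_0),s)+s^\alpha,\qquad
M(x_0,r)=\sup_{r\le s\le1}\frac rs\,b(x_0,s).
\]
Then $r\le M(x_0,r)\le3$. This section proves the following estimate.

\begin{theorem}\label{main}
For every $\eta>0$, $x_0\in\partial\Omega$ and $r\in(0,1]$ there is a polynomial $P$ of degree at most two such that
\[
\|u-P\|_{L^\infty(\Omega\cap B_r(x_0))}\le C\,r^{2-\eta}M(x_0,r).
\]
The constant $C$ is independent of $x_0$ and $r$.
\end{theorem}

Translate so that $x_0=0$, $\nabla u(0)=0$ and $u(0)=0$, and drop $x_0$ from the notation. Fix inner unit normals $\nu$ of $\Omega$ and $\nu'$ of $\Omega'$ at the origin, and put $\rho(x)=x\cdot\nu$. If $\nu\cdot\nu'>0$, set
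\[
e=\frac{\nu'}{\nu\cdot\nu'},\qquad \bar x=x-\rho(x)e,\qquad \sigma(x)=\bar x-\rho(x)e .
\]
Thus $\sigma$ is the oblique reflection that fixes $\nu^\perp$ and reverses $e$. We have $\rho\ge0$ and $\partial_eu\ge0$ on $\overline\Omega$. Let $\mathcal P$ be the space of $\sigma$-invariant polynomials of degree at most two. If $\nu\cdot\nu'\le0$, let $\mathcal P=\{0\}$. Define
\[
\delta(r)=r^{-2}\min_{P\in\mathcal P}\|u-P\|_{L^\infty(\Omega\cap B_r)}.
\]

We pass from scale $R$ to scale $R^{1+\eta}$ in one step. The step is long enough to absorb the powers $R^{-\eps}$ that Lemma~\ref{two} produces.

\begin{prop}\label{step}
Let $0<\eta<\frac1{10}$. There is $R_0\in(0,1)$, independent of $x_0$, such that for $R\le R_0$ and $r=R^{1+\eta}$,
\[
\delta(r)\le\Big(\frac rR\Big)^{1-\eta}\delta(R)+R^{-3\eta}\,b(R).
\]
\end{prop}

\begin{proof}
We use Lemma~\ref{two} with $\eps=\eta^2/200$, and we take $R$ small whenever needed. Write $b=b(R)$. The choice $P=0$ gives $\delta(r)\le Cr^{-\eps}\le R^{-\eta}$, which is enough if $b>R^\eta$. So assume $b\le R^\eta$, and put
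\[
a=Rb,\qquad h=R^{2+20\eps},\qquad \Delta=R^{2-5\eps}b .
\]
Then $\Delta/h\to0$ as $R\to0$, and the definition of $b$ gives
\begin{equation}\label{flat}
B_R\cap\{x\cdot\nu\ge a\}\subset\Omega,\qquad B_R\cap\{y\cdot\nu'\ge a\}\subset\Omega'.
\end{equation}

\smallskip
\noindent\textbf{Step 1: obliqueness.} We claim that $\nu\cdot\nu'\ge R^{4\eps}$. Suppose not, and consider
\[
x=-\tfrac R4\nu'+\tau\nu,\qquad \tau=\tfrac R4\max(\nu\cdot\nu',0)+a\le R^{1+4\eps}.
\]
Then $R/8\le|x|<R$ and $x\cdot\nu\ge a$, so $x\in\Omega$. Since $\nu'\cdot\nabla u\ge0$, convexity and Lemma~\ref{two} give
\[
cR^{2+\eps}\le u(x)\le x\cdot\nabla u(x)\le\tau|\nabla u(x)|\le CR^{2+3\eps}.
\]
This is impossible for small $R$. Hence $e$ is defined, and $1\le|e|\le R^{-4\eps}$.

\smallskip
\noindent\textbf{Step 2: a reflected subsolution.} On the $\sigma$-invariant convex set $Q=\{|\bar x|+|\rho||e|\le R/2\}$ define
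\[
W(x)=u(x^+),\qquad x^+=\bar x+(|\rho|+a)e .
\]
By \eqref{flat}, $x^+\in\Omega\cap B_R$. The function $W$ is non-negative and $\sigma$-invariant. It is convex because $u$ is convex and $\partial_eu\ge0$. Let $f_-$ and $f_+$ be the infimum and supremum of $f$ on $\Omega\cap B_R$. Away from $\{\rho=0\}$, $W$ is a translate of $u$ or of its reflection. Hence $\det D^2W\ge f_-$ in the Alexandrov sense.

On $\partial Q$ we have $|\bar x+|\rho|e|\ge R/(6|e|)$, so $|x^+|\ge R^{1+4\eps}/7$ and $W>h$ by \eqref{sec}. If $|x|\le R^{1+20\eps}$, then $x\in Q$ and $|x^+|\le4R^{1+16\eps}$, so $W(x)\le h/2$. Therefore $S=\{W<h\}$ is a convex domain compactly contained in the interior of $Q$, and
\begin{equation}\label{balls}
B_{R^{1+20\eps}}\subset\{W\le h/2\}\subset S\subset B_{R/2}.
\end{equation}
Let $w$ be the convex solution of
\[
\det D^2w=f_-\ \text{ in }S,\qquad w=h\ \text{ on }\partial S .
\]
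It is smooth in $S$, and $\sigma$-invariant by uniqueness. In particular $\partial_ew\ge0$ where $\rho\ge0$. The comparison principle gives $0\le W\le w\le h$.

\smallskip
\noindent\textbf{Step 3: comparison.} We show that
\begin{equation}\label{comp}
0\le w-u\le C\Delta\ \text{ on }\overline\Omega\cap\overline S,\qquad 0\le w-W\le C\Delta\ \text{ on }S .
\end{equation}
For $x\in\overline\Omega\cap\overline S$ we have $x^+=x+ae$, and the segment from $x$ to $x^+$ lies in $\overline\Omega\cap B_R$. By \eqref{grad},
\begin{equation}\label{uW}
0\le W(x)-u(x)\le Ca|e|R^{1-\eps}\le C\Delta .
\end{equation}
This gives the lower bounds in \eqref{comp}. It also gives $u(x)\le h$, and hence $|\nabla u(x)|<R$ by Lemma~\ref{two}. If in addition $x\in\partial\Omega$, then $\nabla u(x)\in\partial\Omega'\cap B_R$. So \eqref{flat} yields
\begin{equation}\label{neu}
\partial_eu\le a|e|\qquad\text{on }\partial\Omega\cap S .
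\end{equation}

Define $\mu>1$ by $\mu^n=f_+/f_-+b$. By \eqref{grad} we have $f_+/f_-\le1+CR^{\alpha(1-\eps)}$, so $\mu-1\le CR^{-\eps}b$. Consider the minimum over $\overline\Omega\cap\overline S$ of
\[
G=u-\mu(w-h)-2a|e|\rho .
\]
It is not attained in $\Omega\cap S$, since at such a point $\det D^2u\ge\mu^nf_->f_+$. It is not attained on $\partial\Omega\cap S$ either. There the direction $e$ points into $\overline\Omega$, while \eqref{neu} and $\partial_ew\ge0$ give $\partial_eG\le-a|e|<0$.

So the minimum is attained on $\partial S$, where $W=w=h$. By \eqref{uW} it is at least $h-C\Delta$. Hence
\[
u\ge w-(\mu-1)h-C\Delta\ge w-C\Delta\qquad\text{on }\overline\Omega\cap\overline S,
\]
which is the first upper bound in \eqref{comp}.

For the second, it suffices by symmetry to consider $x\in S$ with $\rho(x)\ge0$. If $x+ae\in S$, then
\[
w(x)\le w(x+ae)\le u(x+ae)+C\Delta=W(x)+C\Delta .
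\]
Otherwise $x+\tau e\in\partial S$ for some $0<\tau\le a$, and $w(x)\le h=W(x+\tau e)\le W(x)+C\Delta$.

\smallskip
\noindent\textbf{Step 4: improvement.} Let $P\in\mathcal P$ attain the minimum in $\delta(R)$. Then $|P|\le2\sup_{\Omega\cap B_R}u\le CR^{2-\eps}$ on $\Omega\cap B_R$, and so $|\nabla P|\le CR^{1-\eps}$ on $B_R$. For $x\in S$ with $\rho(x)\ge0$,
\[
|w-P|(x)\le|w-W|(x)+|u-P|(x+ae)+|P(x+ae)-P(x)|\le R^2\delta(R)+C\Delta .
\]
Since $w$ and $P$ are $\sigma$-invariant, the same bound holds on all of $S$.

By \eqref{balls} and \eqref{comp}, we have $w\le3h/4$ on $B_{R^{1+20\eps}}$. As $\min w\ge0$, this ball lies in the set $S_{1/4}$ of Lemma~\ref{int} for $U=w$. Apply that lemma with diameter bound $R$, with $E=R^{-20\eps}$, and with $n/q=\eta/2$.

Let $P'$ be the second order Taylor polynomial of $w$ at the origin. It belongs to $\mathcal P$. Morrey's inequality on $B_{R^{1+20\eps}}$, which contains $B_r$, gives
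\[
\|w-P'\|_{L^\infty(B_r)}\le CR^{-60\eps}\Big(\frac rR\Big)^{3-\eta/2}\big(R^2\delta(R)+\Delta\big).
\]
Combining this with \eqref{comp} and $(R/r)^2=R^{-2\eta}$, we obtain
\[
\delta(r)\le CR^{-60\eps}\Big(\frac rR\Big)^{1-\eta/2}\delta(R)+CR^{-65\eps-2\eta}\,b .
\]
For small $R$ we have $CR^{-60\eps}\le R^{-\eta^2/2}=(r/R)^{-\eta/2}$ and $CR^{-65\eps}\le R^{-\eta}$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\eta<\frac1{10}$ and $r\le R_0$. Put $r_j=r^{(1+\eta)^{-j}}$, and let $J$ be the last index with $r_J\le R_0$. Then $r_J\ge R_0^{1+\eta}$ and $J\le Cr^{-\eta}$. Iterating Proposition~\ref{step} gives
\[
\delta(r)\le\Big(\frac r{r_J}\Big)^{1-\eta}\delta(r_J)+\sum_{j=1}^J\Big(\frac r{r_{j-1}}\Big)^{1-\eta}r_j^{-3\eta}\,b(r_j).
\]
The first term is at most $Cr^{1-\eta}\le Cr^{-\eta}M(r)$. Since $r_{j-1}=r_j^{1+\eta}$, each term of the sum is at most
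\[
r^{-5\eta}\,\frac r{r_j}\,b(r_j)\le r^{-5\eta}M(r).
\]
Thus $\delta(r)\le Cr^{-6\eta}M(r)$. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Global regularity}\label{s4}

\subsection{$W^{3,p}$ regularity}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $\alpha=1$. Fix $1<p<\infty$ and $0<\eta<\frac1{10}$. For small $r$ consider the layer
\[
L_r=\{x\in\Omega:\ r/8\le\dist(x,\partial\Omega)\le r/4\}.
\]
Let $\{x_i\}$ be a maximal $r/4$-separated subset of $\partial\Omega$, and write $M_i=M(x_i,r)$. The balls $B_{r/2}(x_i)$ cover $L_r$.

By \eqref{grad}, the points $\nabla u(x_i)$ are $cr^{1+\eta}$-separated. Applying Lemma~\ref{count} to both domains, we get for each $s\in[r,1]$
\[
\sum_i\frac rs\,b(x_i,s)\le Cr^{2-n-(n-1)\eta}.
\]
Up to a constant factor, the supremum defining $M_i$ may be taken over dyadic $s$, of which there are at most $Cr^{-\eta}$. Since $M_i\le3$,
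\begin{equation}\label{sumM}
\sum_iM_i^p\le C\sum_iM_i\le Cr^{2-n-n\eta}.
\end{equation}

Now let $x\in L_r\cap B_{r/2}(x_i)$. Let $U$ be $u$ minus its tangent plane at $x$, and let $S=\{U<r^{2+2\eta}\}$. By \eqref{sec} with $\eps=\eta$, for small $r$,
\[
B_{r^{1+2\eta}}(x)\subset S_{1/4}\subset S\subset B_{r/16}(x)\subset\Omega\cap B_r(x_i).
\]
The function $f$ is bounded in $C^{1/2}(\overline\Omega)$, so Lemma~\ref{int} applies with $E=r^{-2\eta}$. Its first assertion gives $|D^2u|\le Cr^{-4\eta}$ on $S_{1/8}$. Hence $|\nabla f|\le C(1+|D^2u|)\le Cr^{-4\eta}$ there.

We use the second assertion with the polynomial that Theorem~\ref{main} provides at $x_i$. Since $M_i\ge r$, this gives
\[
\|D^3u\|_{L^p(B_{r^{1+2\eta}}(x))}\le Cr^{n/p-6\eta}\big(r^{-1-\eta}M_i+r^{-4\eta}\big)\le Cr^{n/p-1-10\eta}M_i .
\]
The set $L_r\cap B_{r/2}(x_i)$ is covered by $Cr^{-2n\eta}$ such balls. Summing over $i$ and using \eqref{sumM},
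\[
\int_{L_r}|D^3u|^p\le Cr^{2-p-(3n+10p)\eta}.
\]

Given $\theta>p-2$, choose $\eta$ with $(3n+10p)\eta<\theta+2-p$. Multiply by $r^\theta$ and sum over small dyadic $r$. The remaining part of $\Omega$ is at a fixed distance from the boundary, and there we use Lemma~\ref{int} at a fixed scale with $P=0$. This proves the weighted estimate.

For $1<p<2$ we may take $\theta=0$. We also showed that $|D^2u|\le C\dist(\cdot,\partial\Omega)^{-4\eta}$ for all small $\eta$, so $D^2u\in L^p(\Omega)$. Hence $u\in W^{3,p}(\Omega)$.
\end{proof}

\subsection{The exceptional set}

\begin{proof}[Proof of Theorem~\ref{B}]
Fix $\gamma<\gamma'<\alpha$. Let $Z\subset\partial\Omega$ be the set of $z$ such that $\beta_\Omega(z,2^{-j})>2^{-j\gamma'}$ for infinitely many $j$. By Lemma~\ref{count} with $t=s=2^{-j}$, the points satisfying this inequality for a given $j$ are covered by $C2^{j(n-2+\gamma')}$ balls of radius $2^{-j}$. Hence $\dim_{\mathcal H}Z\le n-2+\gamma'$.

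Define $Z'\subset\partial\Omega'$ in the same way. The map $\nabla v$ is H\"older continuous with every exponent less than one, so it does not increase Hausdorff dimension. Thus $\dim_{\mathcal H}\nabla v(Z')\le n-2+\gamma'$.

Let $x_0\notin Z\cup\nabla v(Z')$, and normalize so that $x_0=0$, $u(0)=0$ and $\nabla u(0)=0$. For the rest of the proof, constants may depend on $x_0$. We have $b(s)\le Cs^{\gamma'}$, and hence $M(r)\le Cr^{\gamma'}$. Theorem~\ref{main} gives quadratic polynomials $P_r$ with $|u-P_r|\le Cr^{2+\gamma}$ on $\Omega\cap B_r$.

The coefficients of degree $d$ of $P_r-P_{r/2}$ are then $O(r^{2+\gamma-d})$. So $P_{2^{-j}}$ converges to a polynomial $P$ with
\[
|u-P|\le C|x|^{2+\gamma}\qquad\text{on }\overline\Omega .
\]
By \eqref{sec}, $P$ has no constant or linear term.

To see that $P$ is positive definite, let $\nu$ be an inner normal at $0$ and let $\xi$ be a unit vector with $\xi\cdot\nu\ge0$. For small $s$ the point $x=s\xi+2s\beta_\Omega(0,2s)\nu$ lies in $\overline\Omega$. By \eqref{sec} with $\eps=\gamma/2$,
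\[
cs^{2+\gamma/2}\le u(x)=s^2P(\xi)+O(s^{2+\gamma}).
\]
Hence $P(-\xi)=P(\xi)>0$. Let $\Sigma_\gamma$ be the set of boundary points at which the stated expansion fails. Letting $\gamma'\downarrow\gamma$ gives $\dim_{\mathcal H}\Sigma_\gamma\le n-2+\gamma$.

Next we show that $\nabla u$ is differentiable at each point of $\partial\Omega\setminus\Sigma_\gamma$. Keep the same normalization. Let $x\in\overline\Omega$ with $s=|x|$ small, and put $t=s^{1+\gamma/2}$. The set $\Omega\cap B_t(x)$ contains a ball of radius $ct$, and $\nabla(u-P)\in C^{1-\eps}(\overline\Omega)$. Taking $\eps$ small,
\[
|\nabla(u-P)(x)|\le C\big(t^{-1}s^{2+\gamma}+t^{1-\eps}\big)\le Cs^{1+\gamma/4}.
\]
In the interior, $D^2u$ is continuous and positive definite. So (1) holds with exceptional set $\Sigma=\bigcap_\gamma\Sigma_\gamma$.

For (2), the map $\nabla u$ is pointwise Lipschitz on $\partial\Omega\setminus\Sigma$, so it sends $\mathcal H^{n-1}$-null subsets of this set to null sets. The image of $\Sigma$ has dimension at most $n-2$. The same argument applies to $\nabla v$.
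\end{proof}

\subsection{Sharpness}

\begin{prop}\label{sharp}
Let $\Omega=(0,1)^n$ and $\Omega'=D\times(0,1)^{n-2}$, where $D$ is a disc of area one, and let $g=g'=1$. Then $u\notin W^{3,2}(\Omega)$. Moreover, $\nabla u$ has an invertible derivative at no point of $\{0\}\times\{0\}\times(0,1)^{n-2}$.
\end{prop}

\begin{proof}
The potential is the sum of the planar potential and $\frac12(x_3^2+\dots+x_n^2)$, so we may take $n=2$. Let $\nu'$ be the inner normal of $D$ at $\nabla u(0)$, and put $\zeta=\nu'\cdot(\nabla u-\nabla u(0))$. The two edges through $0$ are mapped into $\partial D$. By \eqref{grad},
\begin{equation}\label{edge}
0\le\zeta\le C|\nabla u-\nabla u(0)|^2\le C|x|^{3/2}\qquad\text{on both edges.}
\end{equation}
A derivative of $\nabla u$ at $0$ would therefore take values in $(\nu')^\perp$. This proves the second claim.

Suppose that $u\in W^{3,2}$. For $j\ge2$ let $A_j=\Omega\cap\{2^{-j}<|x|<2^{2-j}\}$. Let $m_j$ be the mean of $D^2u$ on $A_j$, and let $\eps_j=\|D^3u\|_{L^2(A_j)}$, so that $\sum\eps_j^2<\infty$.

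By the Poincar\'e inequality, the mean of $|D^2u-m_j|$ on $A_j$ is at most $C\eps_j$. Since consecutive $A_j$ overlap, $|m_{j+1}-m_j|\le C(\eps_j+\eps_{j+1})$, and so $|m_j|\le C\sqrt j$.

We have $\nabla\zeta=D^2u\,\nu'$. By \eqref{edge}, the mean of $\partial_i\zeta$ over the part of the $x_i$-axis in $\partial A_j$ is $O(2^{-j/2})$. The trace inequality therefore gives $|m_j\nu'|\le C(\eps_j+2^{-j/2})$. At a point of $A_j$ where $|D^2u-m_j|\le C\eps_j$, we find
\[
1=\det D^2u\le|D^2u|\,|D^2u\,\nu'|\le C\sqrt j\,(\eps_j+2^{-j/2}).
\]
Thus $\eps_j\ge c/\sqrt j$ for large $j$, which contradicts $\sum\eps_j^2<\infty$.
\end{proof}

\section{Roundness is not a local property}\label{s5}

In this section $g=g'=1$. Suppose that $0\in\partial\Omega\cap\partial\Omega'$, $u(0)=0$ and $\nabla u(0)=0$. The sections are \emph{round} at $0$ if the centered section of each small height $h$ lies between two balls about $0$ of radius comparable to $\sqrt h$ \cite[Definition 6.1]{CT}.

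Roundness holds as soon as $u\le C|x|^2$ on $\Omega$. Indeed, the centered section then contains a ball of radius $c\sqrt h$ by \cite[Proposition 2.3]{CT}, and its volume is comparable to $h^{n/2}$ by the proof of \cite[Theorem 4.1]{CT}. We use two further facts from that paper.
\begin{itemize}
\item[(a)] The ratio $\Theta(r)=r^{-n}|\{x\in\Omega:x\cdot\nabla u(x)\le r^2\}|$ is non-increasing in $r$ \cite[Theorem 3.1]{CT}.
\item[(b)] If the sections are round at $0$, then a sequence of rescalings $r^{-2}u(r\,\cdot)$, $r\to0$, converges in $C^1_{\rm loc}$ to a homogeneous optimal transport map $\varphi$ between the tangent cones \cite[Theorem 4.2]{CT}.
\end{itemize}
In (b), $\varphi$ is convex, positive and homogeneous of degree two. Its gradient is a volume preserving homeomorphism between the cones, with inverse $\nabla\psi$, where $\psi$ is the Legendre transform of $\varphi$. The rescalings of the sets in (a) stay in a fixed ball, and $x\cdot\nabla\varphi=2\varphi$. Hence (a) and (b) give
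\begin{equation}\label{dens}
|\{\varphi\le\tfrac12\}|\ge\Theta(r)\qquad\text{for all }r>0 .
\end{equation}

The pair $(\tC,\tC)$ from \eqref{cone} degenerates under diagonal matrices to a pair of orthants, for which this volume is $\pi/6$. We show that homogeneous maps of $\tC$ stay a definite distance below that value. Degenerations of pairs of cones, and the volume product used below, are studied systematically in \cite{CFT}.

\subsection{A gap for homogeneous maps}

\begin{prop}\label{gap}
There is $c_0>0$ such that every homogeneous optimal transport map $\varphi$ from $\tC$ to $\tC$ satisfies $|\{\varphi\le\frac12\}|\le\frac\pi6-c_0$.
\end{prop}

\begin{proof}
Let $K=\{\varphi\le\frac12\}$ and $K'=\{\psi\le\frac12\}$, regarded as subsets of $\overline\tC$. Homogeneity gives $\psi\circ\nabla\varphi=\varphi$, so $|K|=|K'|$. Also $x\cdot y\le1$ on $K\times K'$.

Let $F=\overline\tC\cap\{x_3=x_1+x_2\}$ be the slanted facet. For $i=1,2$, the divergence theorem applied to $x_ie^{-\varphi}e_i$ gives
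\[
\int_\tC(x_i\varphi_i-1)e^{-\varphi}\,dx=\frac1{\sqrt3}\int_Fx_ie^{-\varphi}\,d\mathcal H^2 .
\]
The same identity holds for $\psi$. The two left sides agree, by the change of variables $y=\nabla\varphi(x)$. Using homogeneity on the right sides, we obtain
\begin{equation}\label{fut}
\int_{F\cap K}x_i\,d\mathcal H^2=\int_{F\cap K'}y_i\,d\mathcal H^2,\qquad i=1,2 .
\end{equation}

Suppose the proposition fails. Then there is a sequence of such maps with $\liminf|K|\ge\pi/6$; we omit its index. Let $\widehat K$ be the set of points of $[0,\infty)^3$ that lie coordinatewise below a point of $K$, and define $\widehat K'$ in the same way.

Reflecting $\widehat K$ and $\widehat K'$ in the coordinate planes gives two symmetric convex bodies, each contained in the polar of the other. The Blaschke-Santal\'o inequality \cite{Sch} yields $|\widehat K||\widehat K'|\le(\pi/6)^2$. Therefore
\[
|\widehat K\setminus K|\to0,\qquad|\widehat K'\setminus K'|\to0 .
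\]

Put $a_i=\max_Kx_i$ and $a_i'=\max_{K'}y_i$. Then $a_ia_i'\le1$. Far along the sequence, both $a_1a_2a_3$ and $a_1'a_2'a_3'$ are at least $|K|\ge\frac12$. Hence
\begin{equation}\label{aa}
\tfrac14\le a_ia_i'\le1\qquad(i=1,2,3).
\end{equation}
The set $\widehat K$ contains the simplex with vertices $0$ and $a_ie_i$. It therefore contains the box
\[
\tfrac14a_3<x_3<\tfrac12a_3,\qquad 0<x_i<\tfrac18\min(a_i,a_3)\quad(i=1,2),
\]
which is disjoint from $\overline\tC$. The volume of this box tends to zero, so
\[
\min(1,a_3/a_1)\,\min(1,a_3/a_2)\to0 .
\]
The same holds for the $a_i'$.

The cone $\tC$ is symmetric in its first two coordinates. After passing to a subsequence, we may thus assume $a_3/a_1\to0$. By \eqref{aa}, $a_1'/a_3'\to0$. The statement for the $a'_i$ then forces $a_3'/a_2'\to0$, and \eqref{aa} gives $a_2/a_3\to0$.

Take a point of $K$ with $x_3=a_3$, and decrease its first coordinate until it reaches $F$. It stays in $K$, because $\varphi_1\ge0$. So the planar convex set $F\cap K$ contains a point with $x_1\ge a_3-a_2$. Since $x_1\ge0$ on $F\cap K$, the mean of $x_1$ over this set is at least $(a_3-a_2)/3$. The mean of $x_2$ is at most $a_2$. Thus, far along the sequence,
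\[
\int_{F\cap K}x_1>\int_{F\cap K}x_2 .
\]
Because $a_1'/a_3'\to0$, the same argument with the first two coordinates exchanged gives
\[
\int_{F\cap K'}y_2>\int_{F\cap K'}y_1 .
\]
These two inequalities contradict \eqref{fut}.
\end{proof}

\subsection{The example}

\begin{proof}[Proof of Theorem~\ref{C}]
The two domains are mirror images, so they have equal volume. They coincide when $\lambda=1$.

Let $x^*=\nabla v(0)$ and $y^*=\nabla u(0)$. If $x^*\ne0$, then \eqref{sec} gives
\[
0<x^*\cdot\big(\nabla u(x^*)-\nabla u(0)\big)=-x^*\cdot y^* .
\]
This is impossible, since both points lie in the closed orthant. Hence $\nabla u(0)=0$. Normalize $u(0)=0$.

Let $A=\operatorname{diag}(\lambda,\lambda^{-1},1)$. The change of variables $(x,y)\mapsto(A^{-1}x,Ay)$ preserves volumes and the pairing $x\cdot y$. It therefore preserves optimality and the ratio $\Theta$. It takes the two domains to
\[
(0,1)^3\cap\{x_3<\lambda x_1+\lambda^{-1}x_2\},\qquad(0,1)^3\cap\{y_3<\lambda^{-1}y_1+\lambda y_2\}.
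\]
As $\lambda\to\infty$, both sets converge in measure to the unit cube. By stability of optimal plans \cite[Theorem 5.20]{Vi}, the plans converge weakly to the plan of the identity map of the cube. Consequently the ratio $\Theta_\lambda$ of the pair $(\Omega_\lambda,\Omega'_\lambda)$ satisfies
\[
\lim_{\lambda\to\infty}\Theta_\lambda(1)=|B_1\cap(0,1)^3|=\frac\pi6 .
\]

Choose $\lambda$ so large that $\Theta_\lambda(1)>\pi/6-c_0$. If the sections were round at $0$, then (b) and \eqref{dens} would give a homogeneous optimal transport map from $\tC$ to $\tC$ that violates Proposition~\ref{gap}. So the sections are not round, and no bound $u\le C|x|^2$ can hold.
\end{proof}

\section{Entire solutions with degenerate densities}\label{s6}

In two dimensions, a partial Legendre transform makes \eqref{deg} linear; compare Daskalopoulos-Savin \cite{DS}. We add a polynomial to the transform of the homogeneous solution. This is analogous to the passage from the flat metric to the Taub-NUT metric in the Gibbons-Hawking ansatz.

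\begin{proof}[Proof of Theorem~\ref{D}]
By \cite{CL} and \cite[Corollary 1.1]{CTY}, problem \eqref{deg} has a positive convex solution $\varphi_0$ that is homogeneous of degree $1+\frac2{k+2}$. It is smooth in the open quadrant and $C^1$ on its closure. In the coordinates $t=x_1-x_2$ and $\rho=x_1+x_2$, the problem reads
\[
\varphi_\rho^{\,k}\det D^2_{t,\rho}\varphi=\kappa\ \text{ for }\rho>|t|,\qquad\varphi_\rho=0\ \text{ for }\rho=|t|,
\]
where $\kappa=2^{-k-2}$.

For fixed $t$, the map $\rho\mapsto s=\partial_\rho\varphi_0$ is an increasing diffeomorphism from $(|t|,\infty)$ to $(0,\infty)$. Define $K_0(t,s)=\varphi_0-s\rho$. For a transform of this kind one has
\begin{equation}\label{PL}
K_s=-\rho,\qquad K_t=\varphi_t,\qquad K_{ss}=-\frac1{\varphi_{\rho\rho}},\qquad K_{tt}=\frac{\det D^2\varphi}{\varphi_{\rho\rho}} .
\end{equation}
Hence $K_0$ is strictly convex in $t$, strictly concave in $s$, and solves
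\begin{equation}\label{lin}
\kappa K_{ss}+s^kK_{tt}=0\ \text{ for }s>0,\qquad K_s(t,0)=-|t| .
\end{equation}

For $c>0$ set
\[
K=K_0+c\left(\frac{\kappa t^2}2-\frac{s^{k+2}}{(k+1)(k+2)}\right),\qquad\varphi_c(t,\rho)=\sup_{s\ge0}\big(K(t,s)+s\rho\big).
\]
Then $K$ also solves \eqref{lin}, with $K_{tt}>0>K_{ss}$ for $s>0$. The map $s\mapsto-K_s$ is again an increasing diffeomorphism from $(0,\infty)$ to $(|t|,\infty)$. So $\varphi_c$ is convex, smooth for $\rho>|t|$, and $C^1$ up to the boundary. By \eqref{PL} and \eqref{lin}, it solves \eqref{deg}.

Finally, $\varphi_c\ge K(t,0)\ge0$. On the boundary $\varphi_c=\varphi_0+c\kappa t^2/2$, which grows quadratically and determines $c$. Since $K_0(0,s)\le0$, on the diagonal we have
\[
\varphi_c(0,\rho)\le\sup_{s\ge0}\left(s\rho-\frac{c\,s^{k+2}}{(k+1)(k+2)}\right)=C\rho^{1+\frac1{k+1}} .\qedhere
\]
\end{proof}

\end{document}
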